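\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Broer's theorem without classification]{A proof of Broer's Chevalley--Shephard--Todd theorem without classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\newcommand{\gotq}{{\mathfrak q}}

\begin{document}

\begin{abstract}
Broer showed that a finite irreducible linear group, over any field, has a polynomial ring of invariants exactly when it is generated by pseudo-reflections and its ring of invariants is a direct summand of the coordinate ring. His proof depends on the classification of irreducible pseudo-reflection groups and on computer calculations.

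We give a short proof by induction on the order of the group, using only textbook commutative algebra. The hypothesis of irreducibility is not needed.
\end{abstract}

\maketitle

\section*{Introduction}
Fix a field $k$, an $n$-dimensional $k$-vector space $V$ and a finite subgroup $G$ of $\GL(V)$, acting on the graded algebra $k[V]=\Sym(V^*)$. An element of $G$ whose fixed vectors form a hyperplane is a {\em pseudo-reflection}, and $G$ is a {\em pseudo-reflection group} when such elements generate it; the trivial group counts as one. We call $G$ {\em coregular} when $k[V]^G$ is a polynomial algebra on $n$ homogeneous generators. It has the {\em direct summand property} when some degree-preserving $k[V]^G$-linear map sends $k[V]$ onto $k[V]^G$.

When $|G|$ is invertible in $k$, averaging gives the direct summand property, and the theorem of Chevalley, Shephard and Todd identifies the coregular groups with the pseudo-reflection groups. For general $G$, Serre proved that coregular groups are pseudo-reflection groups, but the converse fails. Broer conjectured in \cite{Broer2005} that the direct summand property is exactly the missing condition. He confirmed this for abelian groups \cite{BroerA} and for irreducible groups \cite{Broer}. In the irreducible case he went through Kemper and Malle's list \cite{KemperMalle} of the pseudo-reflection groups that are not coregular, and found in each a point stabilizer without the direct summand property. That list rests on the classification of irreducible pseudo-reflection groups, and its exceptional members were treated with MAGMA.

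Recently Chen \cite{Chen} proved the conjecture for $p$-groups in characteristic $p$. He also proved, without classification, that a pseudo-reflection group is coregular if it has a coregular subgroup whose index is invertible in $k$; Liu \cite[Proposition 2.1]{Liu} has a related criterion for local rings. Chen announces a separate paper on Broer's conjecture, which we have not seen.

In this article we prove Broer's theorem by one argument that applies to all groups, irreducible or not, and so obtain the whole conjecture, cf.\ Theorem~\ref{main}. We construct an ideal of $k[V]$ with zero set $V^G$ that is a complete intersection for formal reasons. Induction and the direct summand property then allow us to replace its generators by invariants, and coregularity follows. None of the results of \cite{Broer2005,BroerA,Broer,Chen,KemperMalle,Liu} is assumed.

Several of the ideas have earlier sources. Our ideal is a variant of the ideal of generalized invariants of Kac and Peterson \cite{KacPeterson}, and Lemma~\ref{ci} is modelled on their theorem that this ideal is generated by a regular sequence. The variant uses all coregular subgroups instead of single pseudo-reflections, and is taken relative to $V^G$. The invariants vanishing on $V^G$ were used in \cite{BroerA}, following Nakajima. Translation by fixed vectors is a standard device, used in \cite{BroerA,Broer}. Flatness over the invariants of a coregular subgroup is combined with the relative transfer in \cite{Chen,Liu} as well.

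The first section supplies the subgroups to which the induction hypothesis will be applied. The second states the main theorem and the commutative algebra it requires, and the third carries out the proof.

\section{The pseudo-reflections fixing a point}
Throughout we put $A:=k[V]$ and $B:=A^G$, and $K$ is the quotient field of $A$. By a {\em projection} we mean a degree-preserving $B$-linear map $\pi:A\to B$ with $\pi(1)=1$. One exists as soon as there is any $B$-linear surjection $\phi:A\to B$, graded or not: choose $f_0$ with $\phi(f_0)=1$ and send a form $f$ of degree $d$ to the component of degree $d$ of $\phi(f_0f)$.

For a subgroup $H\leq G$ we have the relative transfer
$$\Tr_H^G:K^H\to K^G,\qquad \Tr_H^G(f)=\sum_{gH\in G/H}g(f).$$
We write $\Tr^G$ when $H$ is trivial, so that $\Tr^G=\Tr_H^G\circ\Tr^H$. The stabilizer of $v\in V$ is denoted by $G_v$. It commutes with the translation $\tau_v$, the automorphism of $A$ and of $K$ given by $\tau_v(f)(z)=f(z+v)$.

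For every $H\leq G$ and $z\in V$,
\begin{equation}\label{separate}
\text{some $x\in A^H$ equals $1$ on $Hz$ and $0$ on $Gz\setminus Hz$.}
\end{equation}
Indeed, take any polynomial with these values and multiply its $H$-conjugates.

The next statement can be deduced from \cite{Broer2005} and \cite[Theorem 1]{Broer}. We prove it directly.

\begin{theorem}\label{stabilizer}
Suppose that $k$ is algebraically closed and that $G$ has the direct summand property. Let $v\in V$, and let $W$ be the group generated by the pseudo-reflections in $G_v$. Then $W$ has the direct summand property, and $[G_v:W]$ is non-zero in $k$.
\end{theorem}

\begin{proof}
A projection $\pi$ extends to a $K^G$-linear form on $K$. As $K/K^G$ is a Galois extension, there is an $a\in K$ with $\pi(f)=\Tr^G(af)$ for all $f\in A$.

We claim that for each $f\in A$ the rational function $b:=\Tr^W(af)$ is regular at $v$. First consider a point $z$ with $G_z\subseteq W$, and choose $x\in A^W$ for this point as in \eqref{separate}. Let $g_1=1,g_2,\ldots,g_s$ represent the left cosets of $W$ in $G$. For $i>1$ we have $g_i^{-1}z\notin Wz$, so $g_i(x)$ vanishes at $z$. Put
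$$\Phi(T):=\prod_{i>1}\bigl(T-g_i(x)\bigr)=\sum_j c_jT^j\in A[T].$$
Then $\Phi(x)$ has the value $1$ at $z$, and
$$b\,\Phi(x)=\sum_{i=1}^s g_i(b)\,\Phi(g_i(x))=\sum_jc_j\Tr_W^G(bx^j)=\sum_jc_j\,\pi(fx^j)\in A.$$
So $b$ is regular at $z$. Hence the zero set of the reduced denominator of $b$ lies in $\bigcup_{g\notin W}V^g$. A component of this zero set through $v$ would be a hypersurface contained in some $V^g$ with $g\notin W$. Then $g$ would be a pseudo-reflection fixing $v$, contrary to the definition of $W$. This proves the claim.

The claim also holds with $g(a)$ in place of $a$, for any $g\in G$, because $g(a)$ corresponds to the projection $\pi\circ g^{-1}$. Let $g$ run through representatives of the right cosets $G_vg$. We may then evaluate the identity
$$1=\Tr^G(a)=\sum_g\Tr_W^{G_v}\bigl(\Tr^W(g(a))\bigr)$$
term by term at $v$, and we find
$$1=[G_v:W]\sum_g\Tr^W(g(a))(v).$$
Thus $[G_v:W]\neq0$ in $k$. Moreover, after replacing $a$ by a suitable $g(a)$, we have $\Tr^W(a)(v)\neq0$.

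It remains to move $v$ to the origin. Since $\tau_v$ commutes with $W$, the map
$$\psi:A\to K^W,\qquad \psi(f):=\tau_v\bigl(\Tr^W(a\,\tau_v^{-1}(f))\bigr)$$
is $A^W$-linear. Its values are regular at $0$, and $\psi(1)(0)\neq0$. Send a form $f$ of degree $d$ to the component of degree $d$ in the power series of $\psi(f)$ at $0$. This defines a degree-preserving $A^W$-linear map $A\to A^W$. It takes $1$ to a non-zero scalar, so it is surjective.
\end{proof}

\section{The main theorem and the tools it requires}

\begin{theorem}\label{main}
Over any field $k$, a finite subgroup $G$ of $\GL(V)$ is coregular if and only if it is a pseudo-reflection group with the direct summand property.
\end{theorem}

The main theorem of \cite{Broer} is the case where $V$ is irreducible.

Necessity is classical. If $G$ is coregular, then $G$ is a pseudo-reflection group by Serre's theorem \cite[Theorem 6.2.2]{Benson}. Also, the Cohen--Macaulay ring $A$ is then free over $B$, with a homogeneous basis containing $1$, and the coefficient of $1$ is a projection. Sufficiency is proved in Section~\ref{details}.

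\subsection{Tools}
Besides the freeness just mentioned, we need three standard facts about ideals. The first is the following, see \cite[Theorem 2.2.8]{BrunsHerzog} or \cite[Theorem 19.9]{Matsumura}.

\begin{theorem}[Ferrand, Vasconcelos]\label{FV}
Let $J$ be a non-zero proper ideal of a regular local ring $R$. If $J/J^2$ is free over $R/J$, then $J$ is generated by a regular sequence. In particular the rank of $J/J^2$ is the height of $J$.
\end{theorem}

The second is Fitting's lemma \cite[\S20.2]{Eisenbud}. Given generators $f_1,\ldots,f_m$ of an ideal $J\subseteq A$, form the ideal generated by all coefficients $a_i$ of all relations $\sum_i a_if_i=0$. This is the $(m-1)$-st Fitting ideal of the module $J$, so it is the same for every system of $m$ generators of $J$.

The third is Macaulay's unmixedness theorem \cite[\S17]{Matsumura}. If forms $f_1,\ldots,f_m\in A$ of positive degree generate an ideal of height $m$, then for $0\leq r\leq m$ all associated primes of $A/(f_1,\ldots,f_r)$ have height $r$.

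Finally we need one elementary class of coregular groups.

\begin{example}\label{cyclic}
The group generated by one pseudo-reflection $\sigma$ of finite order $e$ is coregular. To see this, choose a basis $x_1,\ldots,x_n$ of $V^*$ such that $\sigma$ fixes $x_1,\ldots,x_{n-1}$. The invariant $N:=\prod_{j=1}^{e}\sigma^j(x_n)$ is, up to a scalar, monic of degree $e$ in $x_n$. So $A$ is free of rank $e$ over the polynomial ring $C:=k[x_1,\ldots,x_{n-1},N]$. Therefore $A^{\langle\sigma\rangle}$ is integral over $C$ and has the same quotient field, and hence equals $C$.
\end{example}

\section{Details of the proof}\label{details}
Let $G$ be a pseudo-reflection group and $\pi:A\to B$ a projection. We have to show that $G$ is coregular, or equivalently that $\dim_kB_+/B_+^2=n$, where $B_+$ is the maximal homogeneous ideal. Taking invariants commutes with field extension, so we may assume that $k$ is algebraically closed. We use induction on $|G|$. The trivial group is coregular, so suppose $G\neq1$.

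Put $U:=V^G\neq V$, and let $\gotq\subset B$ be the prime ideal of the invariants that vanish on $U$.

\subsection{A complete intersection}
Call a proper homogeneous ideal of $A$ {\em admissible} if
\begin{enumerate}
\item[(a)] it is stable under $\tau_u$ for every $u\in U$, and
\item[(b)] for every coregular subgroup $H\leq G$, it is generated by $H$-invariants.
\end{enumerate}
The generators in (b) can always be taken homogeneous. A sum of admissible ideals is admissible, so there is a largest admissible ideal $J$. It contains $\gotq$, because $\gotq A$ is admissible. Let $f_1,\ldots,f_m$ be a minimal system of homogeneous generators of $J$, in order of non-decreasing degree.

\begin{lemma}\label{ci}
The zero set of $J$ is $U$, and $m=\codim U$.
\end{lemma}

\begin{proof}
The zero set contains $0$, so by (a) it contains $U$. If $v\notin U$, there is a linear form that vanishes on $U$ and at no point of $Gv$. The product of its $G$-conjugates lies in $\gotq\subseteq J$ and does not vanish at $v$. So the zero set is $U$.

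Let $F$ be the ideal generated by the coefficients of the relations among $f_1,\ldots,f_m$. It is homogeneous, and it is proper because the system is minimal. We check that it is admissible. For $u\in U$ the elements $\tau_u(f_1),\ldots,\tau_u(f_m)$ also generate $J$, so $\tau_u(F)=F$ by Fitting's lemma. If $H\leq G$ is coregular, then $J$ has a minimal system of homogeneous generators $h_1,\ldots,h_m$ in $A^H$. As $A$ is free over $A^H$, the relations among the $h_i$ are generated by relations with coefficients in $A^H$. By Fitting's lemma again, $F$ is generated by $H$-invariants.

Since $J$ is the largest admissible ideal, $F\subseteq J$. This says that $J/J^2=J\otimes_AA/J$ is free over $A/J$ with basis $f_1,\ldots,f_m$. Theorem~\ref{FV}, applied in the local ring of $V$ at the origin, gives $m=\codim U$.
\end{proof}

\subsection{Invariant generators}

\begin{lemma}\label{invariant}
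The generators $f_1,\ldots,f_m$ can be chosen in $B$.
\end{lemma}

\begin{proof}
Suppose that $f_1,\ldots,f_r\in B$ for some $r$ with $0\leq r<m$. Put $I:=(f_1,\ldots,f_r)A$ and $f:=f_{r+1}$. The ideal $I$ is stable under $G$ and under $\pi$. It suffices to prove that $f-\pi(f)\in I$, for then $f$ can be replaced by $\pi(f)$.

Let $H\leq G$ be coregular. By (b) we can write $f$ as a homogeneous $A$-linear combination of $H$-invariant forms in $J$. Those of degree less than $\deg f$ lie in $I$, and the others have scalar coefficients. So
\begin{equation}\label{congruence}
f\equiv f_H\pmod I\quad\text{for some }f_H\in A^H.
\end{equation}
By Example~\ref{cyclic}, every pseudo-reflection in $G$ therefore fixes $f$ modulo $I$. Since these generate $G$,
\begin{equation}\label{fixed}
g(f)\equiv f\pmod I\quad\text{for all }g\in G.
\end{equation}

Now let $v\notin U$, and let $W$ be generated by the pseudo-reflections in $G_v$. This is a proper subgroup of $G$, and it has the direct summand property by Theorem~\ref{stabilizer}. By the induction hypothesis $W$ is coregular. Use \eqref{separate} to find $x\in A^W$ equal to $1$ at $v$ and to $0$ on the rest of $Gv$, and put $c:=\Tr_W^G(x)\in B$. Then
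$$c(v)=[G_v:W]\neq0,$$
again by Theorem~\ref{stabilizer}. With $f_W$ as in \eqref{congruence}, we get from \eqref{fixed} that
$$cf\equiv\sum_{gH\in G/W}g(x)\,g(f_W)=\Tr_W^G(xf_W)\pmod I,$$
where $H=W$. So $cf\in B+I$. The $B$-linear map $1-\pi$ kills $B$ and preserves $I$, hence
$$c\cdot(f-\pi(f))\in I.$$

As $v\notin U$ was arbitrary, the annihilator of the class of $f-\pi(f)$ in $A/I$ has its zero set inside $U$. By Lemma~\ref{ci}, every prime containing this annihilator has height at least $m$. But the annihilator of a non-zero element of $A/I$ is contained in an associated prime, and by Lemma~\ref{ci} and unmixedness these primes have height $r<m$. So $f-\pi(f)\in I$.
\end{proof}

\subsection{Coregularity}
Choose the $f_i$ as in Lemma~\ref{invariant}. They vanish on $U$, so they belong to $\gotq$. Any $b\in\gotq\subseteq J$ can be written as $b=\sum_ia_if_i$ with $a_i\in A$, and then $b=\pi(b)=\sum_i\pi(a_i)f_i$. Thus
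$$\gotq=(f_1,\ldots,f_m)B.$$
The quotient map $V\to V/G$ is finite and $\gotq$ is the ideal of the image of $U$, so $\gotq$ has height $\codim U=m$. Hence the local ring $B_\gotq$ is regular.

The regular locus of $V/G$ is open, so it contains the image of some point $u\in U$. Translation by $-u$ commutes with $G$, and induces an automorphism of $V/G$ that carries the image of $u$ to the image of $0$. Therefore $V/G$ is regular at the image of $0$, that is, $\dim_kB_+/B_+^2=n$. So $G$ is coregular, and Theorem~\ref{main} is proved.\qed

\begin{remark}
Let $G$ be a $p$-group in characteristic $p$ with the direct summand property. Theorem~\ref{stabilizer} with $v=0$, applied over the algebraic closure, shows that $G$ is a pseudo-reflection group. So $G$ is coregular, which recovers \cite[Theorem 1.3]{Chen}.
\end{remark}

\end{document}
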